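\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Alternating knots and cosmetic crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cosmetic crossing conjecture, in its generalized form, for every knot whose double branched cover is an L-space. In particular it holds for all alternating and quasi-alternating knots. We also prove it for all positive knots. For alternating, positive and fibered knots the twist may involve any number of strands, provided the linking number is zero.

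These results come from a restriction valid for every knot: the circle of a cosmetic twist is trivial in the Alexander module and in every finite nilpotent quotient of the commutator subgroup. Two examples mark the limits of this restriction.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in $S^3$. By a \emph{twisting circle} for $K$ we mean an unknot $c\subset S^3-K$ with $\lk(K,c)=0$. It is a \emph{crossing circle} if it bounds a disk meeting $K$ transversely in two points, and it is \emph{nugatory} if it bounds an embedded disk disjoint from $K$. Surgery on $c$ with coefficient $-1/n$ turns $K$ into a knot $K_n\subset S^3$. A crossing change is the case in which $c$ is a crossing circle and $n=\pm1$. We write $K_n\cong K$ if the two knots are isotopic as unoriented knots. This certainly happens when $c$ is nugatory.

The \emph{cosmetic crossing conjecture} of X.-S.~Lin \cite[Problem~1.58]{Kirby} asserts that a crossing change which preserves the oriented knot type is nugatory. Its \emph{generalized} form asserts the same for a crossing circle and any $n\neq0$. The conjecture is known for the unknot \cite{ST}, two-bridge knots \cite{Torisu}, fibered knots \cite{Kalfagianni}, and genus one knots with non-trivial Alexander polynomial \cite{BFKP,Ito1}. See \cite{Wang,KLMWZ} for results using Khovanov homology.

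The work closest to ours concerns the double branched cover $\Sigma_2(K)$. Recall that a rational homology sphere $Y$ is an \emph{L-space} if $\dim\widehat{HF}(Y;\F_2)=|H_1(Y)|$. Lidman and Moore \cite{LM} proved the conjecture when $\Sigma_2(K)$ is an L-space and $H_1(\Sigma_2(K))$ is a sum of cyclic groups of square-free order. Ito \cite{Ito2} treated some further determinants, and Boninger \cite{Boninger} treated special alternating knots. Our first result removes the condition on homology altogether.

\begin{theorem}\label{thm:Lspace}
Suppose that $\Sigma_2(K)$ is an L-space. If $c$ is a crossing circle for $K$ and $K_n\cong K$ for some $n\ne0$, then $c$ is nugatory.
\end{theorem}

By Ozsv\'ath and Szab\'o \cite{OSdouble}, the hypothesis holds for the following knots.

\begin{corollary}\label{cor:alt}
The generalized cosmetic crossing conjecture holds for all alternating knots, all quasi-alternating knots, and all knots whose reduced Khovanov homology over $\F_2$ is thin.
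\end{corollary}

A Seifert surface is \emph{free} if its exterior is a handlebody. We write $\deg\Delta_K$ for the breadth of the Alexander polynomial. The next result allows arbitrary twisting circles.

\begin{theorem}\label{thm:free}
Suppose that $\deg\Delta_K=2g(K)$ and that every minimal genus Seifert surface of $K$ is free. If $c$ is a twisting circle for $K$ and $K_n\cong K$ for some $n\neq0$, then $c$ is nugatory.
\end{theorem}

\begin{corollary}\label{cor:pos}
The conclusion of Theorem~\ref{thm:free} holds if $K$ is alternating, positive, or fibered. In particular, positive knots satisfy the generalized cosmetic crossing conjecture.
\end{corollary}

Both theorems follow from a statement about all knots. Let $G=\pi_1(S^3-K)$. A twisting circle lies in the commutator subgroup $G'$.

\begin{theorem}\label{thm:general}
Let $K$ be any knot and $c$ a twisting circle with $K_n\cong K$ for some $n\neq0$. Then:
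\begin{enumerate}
\item $c$ is zero in the Alexander module $G'/G''$;
\item the two lifts of $c$ to $\Sigma_2(K)$ are null-homologous and have linking number zero;
\item $c$ is trivial in every finite nilpotent quotient of $G'$.
\end{enumerate}
\end{theorem}

This does not prove the conjecture for all knots; Sections~\ref{sec:examples} and \ref{sec:questions} describe what is left.

Our plan resembles Baker and Motegi's proof that a band sum producing a tight fibered knot is a connected sum \cite{BM}. In that proof a Floer-theoretic invariant takes the same value at both ends of a chain of inequalities. Equality therefore holds throughout, and a rigidity theorem for the case of equality identifies the band. Here the hypothesis $K_n\cong K$ plays this role twice. First, it makes the correction terms at the two ends of a definite cobordism cancel, and the rigidity theorem is Elkies' characterization of the lattice $\Z^m$. Applied in a tower of covers, this gives Theorem~\ref{thm:general}. Second, it forces equality in a genus inequality of Gabai, as in \cite{ST,Kalfagianni}. For fibered knots, the idea of obstructing a cosmetic crossing by a closed $4$-manifold is already present in Kalfagianni's work \cite{Kalfagianni}, through results on Lefschetz fibrations.

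Manifolds are smooth and oriented, and homology is integral unless stated otherwise. For a group $\pi$ and a fixed prime $p$ we put $\gamma_1\pi=\pi$ and $\gamma_{j+1}\pi=[\pi,\gamma_j\pi](\gamma_j\pi)^p$. Every homomorphism from $\pi$ to a finite $p$-group kills some $\gamma_j\pi$. If $H_1(\pi;\F_p)$ is finite, then each $\pi/\gamma_j\pi$ is a finite $p$-group.

\section{Proofs of Theorems~\ref{thm:Lspace} and \ref{thm:free} and Corollary~\ref{cor:pos}}

In this section we assume Theorem~\ref{thm:general}. Once its part (2) is available, Theorem~\ref{thm:Lspace} follows by the method of Lidman and Moore \cite{LM}.

\begin{proof}[Proof of Theorem~\ref{thm:Lspace}]
Thicken the crossing disk to a ball $B$ that meets $K$ in two parallel arcs and has $c$ as its equator. The preimage of $B$ in $\Sigma=\Sigma_2(K)$ is a solid torus $N$, and the lifts $\wt c,\wt c\,'$ of $c$ are parallel longitudes on $\partial N$. By Theorem~\ref{thm:general}(2), the core $\kappa$ of $N$ is null-homologous and $\wt c$ is its Seifert longitude.

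The knot $K_n$ is obtained by regluing $B$ by the $n$th power of a Dehn twist along $c$. This map lifts to the $2n$th power of a Dehn twist along $\wt c$. Hence $\Sigma_2(K_n)$ is the result of $\pm1/(2n)$ surgery on $\kappa$. It is orientation-preservingly diffeomorphic to $\Sigma$, which is the result of the same surgery on an unknot in $\Sigma$. Gainullin \cite{Gainullin} proved that a null-homologous knot in an L-space is unknotted if a non-trivial surgery on it gives the same oriented manifold as that surgery on the unknot. Thus $\kappa$ is unknotted, and $\wt c,\wt c\,'$ are null-homotopic in $\Sigma-\operatorname{int}N$.

By the equivariant Dehn's lemma \cite{MY}, the two lifts bound disjoint disks in $\Sigma-\operatorname{int}N$ which are exchanged by the covering involution. Either disk misses the branch set and projects to an embedded disk in $S^3-K$ bounded by $c$.
\end{proof}

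\begin{proof}[Proof of Theorem~\ref{thm:free}]
Suppose that $c$ is not nugatory. Then $K\cup c$ is non-split, so its exterior $E$ is Haken. Since $\lk(K,c)=0$, the knot $K$ has Seifert surfaces disjoint from $c$. Let $F$ be one of least genus. It has positive genus and minimizes the Thurston norm in $E$. By Gabai \cite[Corollary~2.4]{Gabai}, it remains norm minimizing in all but at most one Dehn filling of the boundary torus around $c$. Therefore
\[
g(K)\le g(F)=\max\{g(K),g(K_n)\}=g(K),
\]
and $F$ has minimal genus for both knots. Let $Z\supset c$ be the exterior of $F$, and let $Z_n$ be the result of the surgery on $c\subset Z$. By hypothesis both are handlebodies of genus $2g(K)$.

We claim that $c$ is null-homotopic in $Z$. A Seifert matrix of $F$ has non-zero determinant because $\deg\Delta_K=2g(F)$. Choose a prime $p$ not dividing this determinant. Both push-offs $F\to Z$ are then $\F_p$-homology equivalences. By Mayer--Vietoris, so is a lift of $Z$ to the infinite cyclic cover of the exterior of $K$. Thus $\pi_1Z\to G'$ is an isomorphism on $H_1(\,\cdot\,;\F_p)$, and $H_2(G';\F_p)=0$. Stallings' theorem \cite{Stallings} gives
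\[
\pi_1Z/\gamma_j\pi_1Z\cong G'/\gamma_jG'\qquad\text{for all }j.
\]
These are finite $p$-groups, so $c$ is trivial in all of them by Theorem~\ref{thm:general}(3). Free groups are residually $p$, and the claim follows.

Killing both the meridian and the longitude of $c$ in $\pi_1(Z-c)$ now yields $\pi_1Z$. We obtain a surjection $\pi_1Z_n\to\pi_1Z$ compatible with the inclusions of the common boundary. The two groups are free of the same rank, so this is an isomorphism. Hence a complete meridian system of $Z$ also bounds disks in $Z_n$, and the identity of $\partial Z$ extends to a diffeomorphism $Z\to Z_n$. Consequently, under \emph{every} embedding of $Z$ in $S^3$, the image of $c$ has a non-trivial surgery yielding $S^3$. By Gordon and Luecke \cite{GL}, this image is always unknotted.

Cut $Z$ along an essential disk disjoint from $c$, keep the piece containing $c$, and repeat as long as possible. We reach a handlebody $Z_0$ whose boundary is incompressible in $Z_0-c$. It is not a ball, since $K\cup c$ is non-split. A handlebody of any positive genus embeds in $S^3$ so that its exterior has incompressible boundary; see for instance \cite{Myers}. Such an embedding of $Z_0$ extends to $Z$, which is obtained from $Z_0$ by adding $1$-handles. The complement of the image of $c$ then contains a closed incompressible surface of positive genus. This is impossible for an unknot.
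\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pos}]
We check the hypotheses of Theorem~\ref{thm:free}. They are standard for a fibered knot, whose only minimal genus Seifert surface is the fiber. Alternating and positive knots are homogeneous, so they satisfy $\deg\Delta_K=2g(K)$ \cite{Cromwell}. Every incompressible Seifert surface of a positive knot is free by Ozawa \cite{Ozawa}.

Let $K$ be prime and alternating. The exterior of a non-free minimal genus Seifert surface would contain a closed surface of positive genus that is incompressible in $S^3-K$. Every curve on this surface would have linking number zero with $K$. But Menasco \cite{Menasco} proved that such a surface contains a curve isotopic to a meridian. Finally, the prime summands of an alternating knot are alternating \cite{Menasco}, and a minimal genus Seifert surface of a connected sum is a boundary connected sum of minimal genus surfaces of the summands. So it too is free.
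\end{proof}

\section{Definite self-cobordisms}

Let $Y$ be a closed connected $3$-manifold, and let $W$ be obtained from $Y\times[0,1]$ by attaching $2$-handles along a framed link $L$ with $k\ge1$ components. We call $W$ a \emph{definite self-cobordism} of $Y$ if $\sigma(W)=-k$ and we are given an orientation-preserving identification of its outgoing end with $Y$. We allow $b_1(Y)>0$.

For $i\in\Z$ let $W_i$ be a copy of $W$, running from $Y_{i-1}$ to $Y_i$. We call the $W_i$ \emph{layers} and the $Y_i$ \emph{levels}. Put
\[
W_{a,b}=W_{a+1}\cup\dots\cup W_b,\qquad W_{a,a}=Y_a,\qquad W_\infty=\bigcup_{i\in\Z}W_i .
\]
Let $\Lambda=H_2(W,Y\times0)=\Z^k$, with the basis given by the handles, and consider the exact sequence
\[
H_2(Y)\to H_2(W)\to\Lambda\to H_1(Y).
\]
Let $\Lambda_0\subset\Lambda$ be the image of $H_2(W)$. The intersection form descends to $\Lambda_0$. Since $\sigma(W)=-k$, the subgroup $\Lambda_0$ has finite index and the form on it is negative definite. Thus the components of $L$ are torsion in $H_1(Y)$, and they are all null-homologous exactly when $\Lambda_0=\Lambda$.

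The negative of the intersection form extends to an inner product $\langle\,,\rangle$ on $V=\Lambda\otimes\Q$. Its Gram matrix on $\Lambda$ is the negative of the rational linking matrix of $L$. A star will denote the dual of a lattice in $V$. Let $V_i$ be the copy of $V$ belonging to $W_i$. A class $x\in H_2(W_\infty)$ has \emph{components} $x_i\in V_i$, defined by $\langle x_i,y\rangle=-x\cdot y$ for $y\in H_2(W_i)$.

\begin{lemma}\label{lem:ends}
Let $x,y\in H_2(W_{a,b})$, where $a<b$.
\begin{enumerate}
\item $-x\cdot y=\sum_i\langle x_i,y_i\rangle$.
\item $x_b\in\Lambda$, and if $x_b=0$ then $x$ comes from $H_2(W_{a,b-1})$.
\item $x_{a+1}\in\Lambda^*$, and if $x_{a+1}=0$ then $x$ comes from $H_2(W_{a+1,b})$.
\end{enumerate}
In particular, for any $a\le i\le b$, all components of $x$ vanish if and only if $x$ comes from $H_2(Y_i)$.
\end{lemma}

\begin{proof}
By excision there is an exact sequence
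\[
H_2(W_{a,b-1})\to H_2(W_{a,b})\to H_2(W_b,Y_{b-1})=\Lambda .
\]
Rationally, $H_2(W_b)$ maps onto the last term. By induction we can write $x=\sum\xi_i$ with $\xi_i\in H_2(W_i;\Q)$. Classes from different layers have intersection number zero, so $x_i$ is the image of $\xi_i$ in $V_i$. This gives (1). It also shows that $x$ maps to $x_b$ in the sequence, which gives (2).

For (3), use the exact sequence
\[
H_2(W_{a+1,b})\to H_2(W_{a,b})\to H_2(W_{a+1},Y_{a+1}).
\]
The last group is free on the cocores of the handles, and the intersection pairing identifies it with $\operatorname{Hom}(\Lambda,\Z)$. The image of $x$ is the functional $-\langle x_{a+1},\cdot\,\rangle$. The final assertion follows by applying (2) and (3) repeatedly.
\end{proof}

Let $\cV=\bigoplus_{i\in\Z}V_i$, and let $\cL\subset\cV$ be the image of $H_2(W_\infty)$. The inner product is integral on $\cL$. Hence two unit vectors of $\cL$ are either orthogonal or equal up to sign.

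We will use two known results. Combining results of these two kinds is how Ozsv\'ath and Szab\'o \cite{OSabs} reproved Donaldson's diagonalization theorem.
\begin{itemize}
\item (Behrens--Golla \cite[Section~4]{BG}.) Let $(U,\mathfrak s)$ be a negative semidefinite spin$^c$ cobordism from $(Y,\mathfrak t)$ to $(Y',\mathfrak t')$. Suppose that $\mathfrak t,\mathfrak t'$ are torsion and that $H_1(Y;\Q)\to H_1(U;\Q)$ is injective. Then the twisted correction terms $\underline d\in\Q$ satisfy
\begin{equation}\label{eq:BG}
c_1(\mathfrak s)^2+b_2^-(U)\le 4\underline d(Y',\mathfrak t')-4\underline d(Y,\mathfrak t)+2b_1(Y')-2b_1(Y).
\end{equation}
\item (Elkies \cite{Elkies}.) A positive definite unimodular lattice of rank $m$ has an orthonormal basis if each of its characteristic vectors has square at least $m$.
\end{itemize}

\begin{proposition}\label{prop:basis}
For any definite self-cobordism, $\cL$ has an orthonormal $\Z$-basis.
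\end{proposition}

\begin{proof}
Let $T=\Tor H^2(Y)$. Choose $0<\delta\le1$ so that $\|v\|^2\ge\delta$ for all non-zero $v\in\Lambda_0^*$. Let $r\ge(|T|+1)/\delta$ be a multiple of $|T|!$. Glue the two ends of $W_{0,r}$ to form a closed manifold $X$, whose layers and levels are indexed by $\Z/r$.

\medskip
\emph{Step 1: a diagonal lattice.}
Let $H=H^2(X)/\Tor$. Let $I\subset H$ be the primitive sublattice spanned rationally by the duals of surfaces in $Y_0$. It is isotropic, so $M=I^\perp/I$ is unimodular. By Lemma~\ref{lem:ends}, all the groups $H_2(Y_i)$ have the same image in $H_2(X)$. Thus $I^\perp$ consists of the classes whose restriction to one level, or equivalently to every level, is torsion.

A class $u\in I^\perp$ has components $u_i\in\Lambda_0^*\subset V_i$, defined by $\langle u_i,y\rangle=-u(y)$ for $y\in H_2(W_i)$. Since $u$ vanishes rationally on $Y_0$, it is dual to a class in $H_2(W_{0,r};\Q)$. Lemma~\ref{lem:ends} now identifies $M$, with the sign of its form reversed, with a lattice of rank $rk$ in $\bigoplus_{i\in\Z/r}V_i$.

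The first Chern class of any spin$^c$ structure on $X$ pairs evenly with $I$, and $H\to\operatorname{Hom}(I,\Z)$ is onto. So some spin$^c$ structure has Chern class $w_0\in I^\perp$. Every characteristic vector $w$ of $M$ is the image of an element of $w_0+2I^\perp$. It is therefore the image of $c_1(\mathfrak s)$ for some $\mathfrak s$ that is torsion on $Y_0$.

Cut $X$ along $Y_0$. Then $(W_{0,r},\mathfrak s)$ is a negative semidefinite cobordism from a torsion spin$^c$ manifold \emph{to itself}. Its handles are attached along torsion classes, so they do not change the rational first homology. The right side of \eqref{eq:BG} vanishes, and we get $\|w\|^2\ge rk$. By Elkies' theorem, $M$ has an orthonormal basis.

\medskip
\emph{Step 2: moving a unit vector off a level.}
Let $u\in H^2(X)$ represent a unit vector of $M$. At most $1/\delta$ of its components are non-zero. By the choice of $r$, there are $|T|$ consecutive layers in which its components vanish. The restrictions of $u$ to the $|T|+1$ levels bounding these layers lie in $T$. So two of them agree, say at $Y_a$ and $Y_b$, where $0<b-a\le|T|$.

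Since $b-a$ divides $r$, the manifold $X$ is a cyclic union of translates of $W_{a,b}$. The translates of $u|_{W_{a,b}}$ agree on the common levels. By Mayer--Vietoris they are the restrictions of a class $v\in H^2(X)$. This class is torsion on every level, all its components vanish, and $(u-v)|_{Y_a}=0$. Hence $u-v$ comes from
\[
H^2(X,Y_a)\cong H_2(W_{a,a+r}).
\]
We obtain a unit vector $e(u)\in\cL$ whose $i$th component is $u_{i\bmod r}$ for $a<i\le a+r$, and zero otherwise. We choose the integer $a$ in its class modulo $r$ so that $a<1\le a+r$.

\medskip
\emph{Step 3: spanning.}
Let $u$ run over an orthonormal basis of $M$. No two of the $e(u)$ agree up to sign, so they are orthonormal. For $x\in V_1$ we have
\[
\|x\|^2=\sum_u\langle x,u_1\rangle^2=\sum_u\langle x,e(u)\rangle^2 .
\]
This is equality in Bessel's inequality, so $x$ lies in the span of the $e(u)$. By translation, the unit vectors of $\cL$ span $\cV$ over $\Q$. Since $\cL$ is integral, they span $\cL$ over $\Z$.
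\end{proof}

We draw two consequences for the attaching link.

\begin{lemma}\label{lem:null}
Suppose that every non-zero vector of $\Lambda$ and of $\Lambda^*$ has square greater than $1/2$. Then every component of $L$ is null-homologous in $Y$.
\end{lemma}

\begin{proof}
Represent a unit vector $e\in\cL$ by a class in $H_2(W_{a,b})$ with $b-a$ minimal. By Lemma~\ref{lem:ends}, both $e_{a+1}\in\Lambda^*$ and $e_b\in\Lambda$ are non-zero. If $a+1<b$, then $1\ge\|e_{a+1}\|^2+\|e_b\|^2>1$. So $e$ lies in the lattice $\Lambda_0$ of a single layer.

By Proposition~\ref{prop:basis}, the integral lattice $\Lambda_0$ therefore contains an orthonormal basis of $V$, and $\Lambda_0=\Lambda_0^*$. Lemma~\ref{lem:ends}(3) gives $\Lambda_0\subset\Lambda^*$. Dualizing, $\Lambda\subset\Lambda_0^*=\Lambda_0$.
\end{proof}

\begin{proposition}\label{prop:nilpotent}
Suppose that every component of $L$ is null-homologous in $Y$. Then for every prime $p$, each component is trivial in every finite $p$-group quotient of $\pi=\pi_1Y$.
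\end{proposition}

\begin{proof}
We assume that all components of $L$ lie in $\gamma_j\pi$, and show that they lie in $\gamma_{j+1}\pi$. Put $Q=\pi/\gamma_j\pi$.

\medskip
\emph{Step 1: the cover is a definite self-cobordism.}
The fundamental group of either end of $W$ maps onto $\pi_1W$. By our assumption, the incoming end induces an isomorphism $Q\to\pi_1W/\gamma_j\pi_1W$. The outgoing end induces a surjection between the same two finite groups, so it also induces an isomorphism.

Let $\wt W\to W$ be the cover belonging to $\gamma_j\pi_1W$. Both of its ends are the cover $\wt Y\to Y$ belonging to $\gamma_j\pi$, so the identification of the ends lifts. Gluing the ends of $\wt W$ gives a $|Q|$-sheeted cover of the closed manifold obtained by gluing the ends of $W$. By Novikov additivity and the multiplicativity of the signature, $\sigma(\wt W)=-k|Q|$. As $\wt W$ has $k|Q|$ handles, it is a definite self-cobordism of $\wt Y$.

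The map $\varpi\colon\wt W_\infty\to W_\infty$ is a regular cover with group $Q$. It is classified by a homomorphism $\rho\colon\pi_1W_\infty\to Q$ extending the projection $\pi_1Y_0\to Q$. It commutes with the shift $s$ by one layer. Hence $s$ normalizes the deck group, and some power $s^N$ with $N\ge1$ centralizes it.

\medskip
\emph{Step 2: $\varpi$ maps $\wt\cL$ onto $\cL$.}
By Lemma~\ref{lem:ends}, $\varpi$ induces a map $\wt\cV\to\cV$ taking $\wt\cL$ into $\cL$. It is onto $\cV$ by transfer, and
\begin{equation}\label{eq:push}
\langle\varpi x,\varpi y\rangle=\sum_{g\in Q}\langle x,gy\rangle .
\end{equation}
Let $\mathcal E$ be the set of pairs $\{\pm e\}$ of unit vectors in $\wt\cL$. By Proposition~\ref{prop:basis}, one vector from each pair gives a basis of $\wt\cV$. The group $Q$ acts on $\mathcal E$.

If $g\in Q$ has order two, then $\langle x,gx\rangle$ is even for every $x\in\wt\cL$. Indeed, represent $x$ by a surface $S$ whose projection is a generic immersion. Then $S$ and $gS$ are transverse, and $g$ acts freely on $S\cap gS$. It follows that the stabilizer of a pair $\{\pm e\}$ has odd order, and hence fixes $e$. By \eqref{eq:push}, $\|\varpi e\|^2$ is the order of this stabilizer, and different $Q$-orbits have orthogonal images. So the vectors $\varpi e$, one for each element of $\mathcal E/Q$, form an orthogonal basis of $\cV$.

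Now $\wt\cV$ and $\cV$ are free $\Q[s^{\pm N}]$-modules of ranks $Nk|Q|$ and $Nk$, and $\langle s^N\rangle$ permutes the two bases freely up to sign. Therefore $\mathcal E/\langle s^N\rangle$ has $Nk|Q|$ elements, which fall into $Nk$ orbits under $Q$. Each orbit must have $|Q|$ elements, so all stabilizers are trivial. Thus the $\varpi e$ form an orthonormal basis of $\cV$ contained in $\cL$, and they generate $\cL$.

\medskip
\emph{Step 3: the next central extension.}
This step is the usual relation between $H_2$ and central series, as in \cite{Stallings,Dwyer}. Let $\theta\in H^2(Q;\gamma_j\pi/\gamma_{j+1}\pi)$ be the class of the central extension $\pi/\gamma_{j+1}\pi\to Q$. The class $\rho^*\theta$ pulls back to zero on $\wt W_\infty$. It also vanishes on $Y_0$, since $\pi\to Q$ lifts to the extension. By Step~2 and Lemma~\ref{lem:ends}, the images of $H_2(\wt W_\infty)$ and $H_2(Y_0)$ generate $H_2(W_\infty)$. So $\rho^*\theta$ evaluates to zero on all of $H_2(W_\infty)$.

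Write a component $l$ of $L\subset Y_0$ as a product of commutators $\prod[a_i,b_i]$ in $\pi$. The corresponding singular surface in $Y_0$, together with the core of the handle on $l$, is a closed surface in $W_1$. Up to sign, the value of $\rho^*\theta$ on this surface is the product of the commutators of lifts of $\rho(a_i),\rho(b_i)$ to $\pi/\gamma_{j+1}\pi$. This product is the class of $l$. Hence $l\in\gamma_{j+1}\pi$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

Let $K$, $c$ and $n$ be as in the theorem. After mirroring we may assume $n>0$. The $-1/n$ surgery on $c$ is equivalent to $-1$ surgery on each of $n$ push-offs of $c$ along its Seifert framing. Let $U$ be the trace of these surgeries on $S^3\times[0,1]$. It has signature $-n$ and contains the annulus $K\times[0,1]$, running from $K$ to $K_n$.

Because $\lk(K,c)=0$, for each $q\ge2$ there is a $q$-fold cyclic cover $U_q$ of $U$ branched along this annulus. It is built on the $q$-fold branched cover $\Sigma_q(K)$ by attaching $qn$ handles along the lifts of the push-offs. Fix an orientation-preserving diffeomorphism $f$ of $S^3$ taking $K_n$ to $K$, and lift it to identify $\Sigma_q(K_n)$ with $\Sigma_q(K)$.

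\begin{lemma}\label{lem:definite}
$U_q$ is a definite self-cobordism of $\Sigma_q(K)$.
\end{lemma}

\begin{proof}
Glue two copies of $U$ cyclically by $f$, obtaining a closed manifold of signature $-2n$. The two annuli form a torus, whether or not $f$ preserves the direction of the knot. The surgery preserves the Seifert framing of $K$, so this torus has self-intersection zero. Two copies of $U_q$ glue to a $q$-fold cyclic cover branched along the torus. For a branch surface of self-intersection zero the signature is multiplied by $q$ \cite{Hirzebruch}. Novikov additivity gives $\sigma(U_q)=-qn$.
\end{proof}

In particular the $q$ lifts of $c$ are torsion in $H_1(\Sigma_q(K))$. Let $B_q$ be their rational linking matrix with respect to the lifted Seifert framing. It is symmetric and circulant. The Gram matrix of $\Lambda$ for $U_q$ is
\[
A_q=I-B_q\otimes\mathbf 1_n,
\]
where $\mathbf 1_n$ is the $n\times n$ matrix with all entries $1$.

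Let $E$ be the exterior of $K\cup c$, and let $m,\ell$ be the meridian and longitude of $c$. For a root of unity $\omega$, let $\C_\omega$ be the local system on $E$ in which a loop $g$ acts by $\omega^{\lk(g,K)}$. In the complement of the lifts of $c$ in $\Sigma_q(K)$, their meridians are rationally independent, and $B_q$ expresses the lifted longitudes in terms of them. Now pass to the eigenspaces of the deck transformation. We see that $m\ne0$ in $H_1(E;\C_\omega)$, and that the eigenvalues of $B_q$ are the numbers $\lambda_\omega$ with $\omega^q=1$ defined by
\[
\ell=\lambda_\omega m\quad\text{in }H_1(E;\C_\omega).
\]
So $\lambda_\omega$ is real and does not depend on $q$, and $\lambda_1=0$. Since $A_q$ is positive definite, $1-n\lambda_\omega>0$.

\begin{lemma}\label{lem:lambda}
If $\Delta_K(\omega)\ne0$, then $\lambda_\omega=0$.
\end{lemma}

\begin{proof}
Let $R=\Q[t^{\pm1}]$ and $H=H_1(E;R)$, with the coefficients twisted by the linking number with $K$. The quotients $H/Rm$ and $H/R(m-n\ell)$ are the rational Alexander modules of $K$ and $K_n$. Both have order $\Delta_K$. Since $m$ is non-zero in infinitely many specializations, $H$ has rank one.

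Write $\bar x$ for the image of $x\in H$ in $H/\Tor H\cong R$. The order of $H/Rx$ is $\bar x$ times the order of $\Tor H$. Hence
\[
\bar m-n\bar\ell=at^j\,\bar m\qquad\text{for some }a\in\Q^\times,\ j\in\Z .
\]
If $\Delta_K(\omega)\ne0$, then neither $\bar m$ nor the order of $\Tor H$ vanishes at $\omega$, so $1-n\lambda_\omega=a\omega^j$. The left side is real, and this holds for all but finitely many roots of unity. Thus $j=0$. Taking $\omega=1$ gives $a=1$.
\end{proof}

\begin{lemma}\label{lem:lifts}
For every $q\ge2$, the lifts of $c$ are null-homologous in $\Sigma_q(K)$.
\end{lemma}

\begin{proof}
If $q$ divides $q'$, the branched cover $\Sigma_{q'}(K)\to\Sigma_q(K)$ maps each lift of $c$ homeomorphically onto a lift of $c$. So it suffices to treat large $q$. By Lemma~\ref{lem:lambda},
\[
A_q^{\pm1}-I=\sum_{\omega^q=1,\ \Delta_K(\omega)=0}\bigl((1-n\lambda_\omega)^{\pm1}-1\bigr)\Pi_\omega ,
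\]
where the $\Pi_\omega$ are mutually orthogonal rank one projections whose entries have modulus $1/(qn)$. Only finitely many $\omega$ occur as $q$ varies. Hence there is a constant $C\ge1$, independent of $q$, with two properties: the eigenvalues of $A_q^{\pm1}$ are at least $1/C$, and the entries of $A_q^{\pm1}-I$ have modulus at most $C/q$.

Let $v\ne0$ be an integer vector with $v^{\mathsf T}A_q^{\pm1}v\le1$. Then $\sum|v_i|\le\sum v_i^2\le C$, and therefore
\[
v^{\mathsf T}A_q^{\pm1}v\ \ge\ \sum v_i^2-\frac Cq\Bigl(\sum|v_i|\Bigr)^2\ \ge\ 1-\frac{C^3}q .
\]
The Gram matrices of $\Lambda$ and $\Lambda^*$ are $A_q$ and $A_q^{-1}$. So Lemma~\ref{lem:null} applies once $q>2C^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(1) Put $\mathcal A=G'/G''$. Then $H_1(\Sigma_q(K))=\mathcal A/(t^q-1)\mathcal A$, and every finite quotient module of $\mathcal A$ is a quotient of one of these groups. A finitely generated $\Z[t^{\pm1}]$-module is residually finite. Hence Lemma~\ref{lem:lifts} gives $c=0$ in $\mathcal A$.

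(2) The lifts are null-homologous by Lemma~\ref{lem:lifts}. Since $\Delta_K(\pm1)\neq0$, Lemma~\ref{lem:lambda} gives $B_2=0$.

(3) A finite nilpotent group is a product of $p$-groups, so it suffices to consider the quotients $G'/\gamma_jG'$ for each prime $p$. They are finite, because $\Delta_K(1)=\pm1$ makes $\mathcal A\otimes\F_p$ finite. Let $\mu$ be a meridian of $K$, and choose $q\ge2$ so that conjugation by $\mu^q$ is trivial on $G'/\gamma_jG'$. Then $G'\to G'/\gamma_jG'$ factors through
\[
\pi_1\Sigma_q(K)=\bigl(G'\rtimes\langle\mu^q\rangle\bigr)/\langle\!\langle\mu^q\rangle\!\rangle .
\]
By Lemmas~\ref{lem:definite} and \ref{lem:lifts} and Proposition~\ref{prop:nilpotent}, the lifts of $c$ are trivial in every finite $p$-group quotient of this group.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Mirror images and Seifert forms}
In Theorems~\ref{thm:Lspace}, \ref{thm:free} and \ref{thm:general} one cannot allow $K_n$ to be the mirror image of $K$. Nor is it enough in Theorem~\ref{thm:general} that the Seifert forms agree.

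\begin{example}
For odd $h$, the pretzel knot $P(-3,3,h)$ has Seifert matrix
\[
S_h=\begin{pmatrix}0&2\\1&(h+3)/2\end{pmatrix}.
\]
Let $c$ encircle the third band. Its lift to the double branched cover is the second generator in the presentation $S_h+S_h^{\mathsf T}$, and has order $3$. In particular $c$ is not nugatory. One twist along $c$ takes the stevedore knot $P(-3,3,1)$, which is alternating, to its mirror image $P(-3,3,-1)$. Three twists replace $S_h$ by the congruent matrix $S_{h+6}$.
\end{example}

\subsection{A band sum of additive genus}
The conclusions of Theorem~\ref{thm:general} do not by themselves force $c$ to be nugatory.

\begin{example}\label{ex:band}
Baker and Motegi \cite[Example~4.2]{BM} give a prime knot $K$ with a minimal genus Seifert surface $F=F_1\cup\beta\cup F_2$. Here $F_1$ and $F_2$ span non-trivial knots and are separated by a sphere, and $\beta$ is a band. Let $Z$ be the exterior of $F$, and let $c\subset\partial Z$ encircle $\beta$. If $c$ were nugatory, it would bound a disk in $Z$ because $F$ is incompressible, and $K$ would be composite.

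The curve $c$ separates $\partial Z$, so it bounds a surface in $Z$. Conclusion (2) follows. Attaching a $2$-handle to $Z$ along $c$ gives the exterior $Z^+$ of $F_1\sqcup F_2$. We have $H_1(Z)\cong H_1(Z^+)$, and $H_2(Z^+)$ is generated by a sphere. By \cite{Stallings}, $\pi_1Z\to\pi_1Z^+$ induces an isomorphism on all lower central quotients. So $c$ dies in every nilpotent quotient of $\pi_1Z$, and hence of $G'$. This gives conclusions (1) and (3).
\end{example}

\section{Further discussion and questions}\label{sec:questions}

\subsection{Non-free Seifert surfaces}
In the proof of Theorem~\ref{thm:free}, freeness is what lets us pass from the $p$-group quotients of $\pi_1Z$ to $\pi_1Z$ itself. Example~\ref{ex:band} shows that this passage can fail. For band sums, however, Wang \cite{Wang} has excluded cosmetic twists of the band by means of Khovanov homology.

\begin{question}
Can Theorem~\ref{thm:general} be combined with Khovanov homology to prove the conjecture for all knots with $\deg\Delta_K=2g(K)$?
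\end{question}

\subsection{Alexander polynomial one}
If $\Delta_K=1$, then $G'$ is perfect, and parts (1) and (3) of Theorem~\ref{thm:general} say nothing. The knot group still has many finite quotients. But a cover extends over the trace of the twist only when $c$ lifts to it, and our induction provides no way to enter a non-abelian simple quotient.

\begin{question}
If $K_n\cong K$ for some $n\neq0$, must $c$ be trivial in every finite quotient of $G$?
\end{question}

Since knot groups are residually finite, a positive answer would make $c$ null-homotopic in $S^3-K$.

\end{document}
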